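# Center manifolds for Hamiltonian PDEs with loss of derivatives

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a Hamiltonian system $\partial_tu=JH'(u)$ near an equilibrium where the Hessian of $H$ has finite Morse index. The anti-self-dual operator $J$ is arbitrary, the nonlinearity may be as unbounded as the linear part, and no smoothing or dispersive estimate is assumed. We prove that the linear exponential trichotomy of Lin and Zeng gives rise to local center-stable, center-unstable and center manifolds, which are Lipschitz graphs of finite codimension. The proof replaces the usual cut-off by a monotone extension of the vector field. When $H$ is regular on the energy space, we also construct the stable and unstable manifolds. An example shows that the neighborhood in our theorem cannot be replaced by a ball of the energy space. The results apply to KdV type equations with general dispersion, quasilinear wave equations, and capillary-gravity water waves.

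## 1 Introduction

We are concerned with the dynamics of
$$\partial_tu=F(u)=JH'(u)\tag{1.1}$$
near the equilibrium $u=0$ in a real Hilbert space $X$. Here $J:X^*\supset D(J)\to X$ satisfies $J^*=-J$, and $L=H''(0)$ has finitely many negative directions. Many coherent states of dispersive and fluid models lead to this setting.

*Background: linear and nonlinear trichotomy.* Lin and Zeng [14] proved that $X=E^u\oplus E^c\oplus E^s$, where $E^{u,s}$ are finite dimensional and $e^{tJL}$ grows at most polynomially on $E^c$. One of their stated motivations was the construction of the corresponding invariant manifolds of (1.1). The center-stable manifold contains all solutions that stay near the equilibrium in forward time, and the center manifold contains all small global solutions. For a Hamiltonian PDE, $E^c$ is infinite dimensional.

*Background: loss of derivatives.* For semilinear equations these manifolds are well understood [2, 5, 18]. Quasilinear equations can be treated when the linear part has maximal regularity [16]. Renardy [19] obtained finite dimensional center manifolds for dissipative hyperbolic equations. For the generalized KdV equation, Jin, Lin and Zeng [9] recovered the lost derivative by dispersive smoothing.

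Without any smoothing, the available results concern stable and unstable manifolds. See [13, 15] for the Euler equations. The closest work is that of Shatah and Zeng [20], who construct stable and unstable manifolds for a general class of quasilinear PDEs, including capillary water waves. We know of no corresponding general theorem for center manifolds.

The obstacle is the cut-off. Solutions on a stable manifold decay, so they stay where the equation is under control. Solutions on a center manifold may leave that region, so the equation must be modified outside it. Energy estimates control the difference of two solutions in a *weak* norm, provided both are small in a *strong* norm. A cut-off in the weak norm does not keep the strong norm small. A cut-off in the strong norm is not Lipschitz in the weak one.

We now describe our results and the main idea.

**Center manifolds.** Theorem 2.1 gives center-stable, center-unstable and center manifolds in two settings. In the first, $H''$ is Lipschitz on the energy space, and nothing more is assumed of $J$. In the second, the equation is quasilinear on a scale of spaces.

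No cut-off of the unbounded terms is used. We restrict the vector field to a small strong ball and read the energy estimate as saying that this restriction is *monotone* up to small terms. A monotone map with bounded range can be extended from an arbitrary set to the whole space with the same bound. The extended equation obeys the same difference estimate, and all its solutions have small speed in the center directions. Small speed is what is needed to control the solution dependent metric in the energy estimate. A cone argument then produces the invariant graph.

The extension lemma is a variant, with a parameter, of theorems of Kirszbraun [11], Debrunner and Flor [6] and Minty [17]. The cone argument is classical [2], and variable metrics go back to Kato [10]. The resulting Theorem 3.1 does not use the Hamiltonian structure.

**Stable and unstable manifolds.** In the first setting we also prove local well-posedness for data of small speed, and construct the stable and unstable manifolds (Theorem 2.2). Thus spectral instability implies nonlinear instability for every $J$.

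**Failure in the energy space.** The manifolds are locally invariant relative to a neighborhood on which $\|F(u)\|$ is small. This restriction cannot be dropped. Theorem 2.3 gives a smooth Hamiltonian with $n^-(L)=\dim E^u=1$ for which whole open sets of data, arbitrarily close to the equilibrium, stay near it forever.

**Hamiltonian PDE models.** We check the hypotheses for KdV type equations, quasilinear wave equations, and periodic capillary-gravity water waves in two and three dimensions.

The results are stated in Section 2. Section 3 proves the invariant graph theorem, and Section 4 constructs an inner product adapted to $JL$. Sections 5, 6 and 7 prove the three main theorems, and Section 8 treats the models.

## 2 Main results

### 2.1 Set-up

The linear hypotheses are those of [14].

**(H1)** $J:X^*\supset D(J)\to X$ is densely defined and $J^*=-J$.

**(H2)** $L:X\to X^*$ is bounded and symmetric. There are closed subspaces $X_\pm$ with $X=X_-\oplus\ker L\oplus X_+$ and $n^-(L):=\dim X_-<\infty$, such that $\langle L\cdot,\cdot\rangle$ is negative on $X_-$ and uniformly positive on $X_+$.

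**(H3)** Every functional vanishing on $X_-\oplus X_+$ belongs to $D(J)$.

If $\dim\ker L<\infty$, then (H3) holds for a suitable choice of $X_\pm$. We use the following result.

**Theorem A** ([14, Theorem 2.2 and Corollary 12.1]). *The operator $A=JL$ generates a $C^0$ group, and $D(A^*)=D(J)$. There is an invariant splitting $X=E^u\oplus E^c\oplus E^s$ with the following properties.*

- *$E^u$ and $E^s$ are finite dimensional subspaces of $D(A)$, and $E^c$ is $L$-orthogonal to both.*
- *For some $\lambda_u>0$, the spectra of $A|_{E^u}$ and $-A|_{E^s}$ lie in $\{\operatorname{Re}\lambda\ge\lambda_u\}$.*
- *$e^{tA}|_{E^c}$ grows at most polynomially as $t\to\pm\infty$.*

Let $P^{u,c,s}$ be the projections, $E^{cs}=E^c\oplus E^s$ and $E^{cu}=E^c\oplus E^u$. We assume $E^u\ne\{0\}$. Let $X^j=D(A^j)$, with graph norm $\|\cdot\|_j$ and $X^0=X$. On the nonlinearity we make **one** of the following assumptions. Each comes with an integer $k$ and a measure of size $|u|_*$.

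**(E)** $H$ is $C^2$ near $0\in X$, $H''$ is Lipschitz, $H'(0)=0$ and $H''(0)=L$. We put $F=JH'$, $k=0$, and $|u|_*=\|u\|+\|F(u)\|$ for $H'(u)\in D(J)$.

**(Q)** For some $k\ge1$ there is a Lipschitz map $u\mapsto L(u)$, from a neighborhood of $0$ in $X^k$ to the bounded symmetric operators $X\to X^*$, with $L(0)=L$ and the following properties.

- The operator $A(u)=JL(u)$ is bounded from $X^{j+1}$ to $X^j$. It is a Lipschitz function of $u\in X^k$ for $0\le j<k$, and of $u\in X^{k+1}$ for $j=k$.
- $F$ is $C^1$ from a neighborhood of $0$ in $X^{k+1}$ to $X^k$, with $F(0)=0$ and $F'(u)=A(u)$.

We put $|u|_*=\|u\|_{k+1}$. In applications $L(u)=H''(u)$.

Let $\mathcal U_\delta=\{|u|_*\le\delta\}$. A *solution* is a locally Lipschitz curve in $X^k$ satisfying $\partial_tu=F(u)$ for almost every $t$.

### 2.2 Center manifolds

**Theorem 2.1.** *Assume (H1–3) and either (E) or (Q). Let $0<\alpha<\beta<\lambda_u$. There are $C,\delta_0>0$ such that for each $\delta\le\delta_0$ there are maps $\phi^{u,s}:X^k\to E^{u,s}$, vanishing at $0$ and with Lipschitz constant at most $C\delta$, with the following properties. Put $\Phi^{u,s}=P^{u,s}-\phi^{u,s}$ and*
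$$W^{cs}=\{\Phi^u=0\},\qquad W^{cu}=\{\Phi^s=0\},\qquad W^c=W^{cs}\cap W^{cu}.$$
*Let $u,u':[0,T]\to\mathcal U_\delta$ be solutions.*

*(i) If $u(t)$ belongs to one of these three sets for some $t$, then it does so for all $t\in[0,T]$.*

*(ii) $\|\Phi^u(u(0))\|\le Ce^{-\beta T}\|\Phi^u(u(T))\|$ and $\|\Phi^s(u(T))\|\le Ce^{-\beta T}\|\Phi^s(u(0))\|$.*

*(iii) If $u$ and $u'$ lie in $W^{cs}$, then*
$$\|u(T)-u'(T)\|_k\le Ce^{\alpha T}\|u(0)-u'(0)\|_k,\qquad |u(T)|_*\le Ce^{\alpha T}|u(0)|_*.$$
*The same holds on $W^{cu}$ with time reversed.*

By the contraction principle, $W^{cs}$, $W^{cu}$ and $W^c$ are graphs of $O(\delta)$-Lipschitz maps over the intersections of $E^{cs}$, $E^{cu}$ and $E^c$ with $X^k$. By (ii), a solution that stays in $\mathcal U_\delta$ for all $t\ge0$ lies on $W^{cs}$ and approaches $W^c$ exponentially. A solution that stays in $\mathcal U_\delta$ for all $t\in\mathbf R$ lies on $W^c$.

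**Remark 2.1.** Suppose solutions can be continued as long as they remain in $\mathcal U_\delta$. By (iii), a solution starting on $W^{cs}$ with $|u(0)|_*=\rho$ remains there until $T=\alpha^{-1}\log(\delta/C\rho)$, and $\alpha$ may be arbitrarily small. If $2\alpha<\beta$, the variation of constants formula for $P^uu$ on $[0,T]$ gives $\|P^uu(0)\|\le C_\delta\rho^2$. In this sense $W^{cs}$ is tangent to $E^{cs}$.

**Remark 2.2.** We prove only Lipschitz regularity. As usual, the manifolds need not be unique. Theorem 2.1 does not cover a state dependent $J$, as in the Euler equation, or an infinite Morse index, as for water waves without surface tension.

### 2.3 Stable and unstable manifolds

**Theorem 2.2.** *Assume (H1–3) and (E), and let $0<\beta<\lambda_u$. There is $C>0$ such that the following holds for all small $\delta$.*

*(i) If $|u_0|_*\le\delta/C$, there is a unique solution $u:[-1,1]\to\mathcal U_\delta$ with $u(0)=u_0$.*

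*(ii) If $\xi_0\in E^u$ and $\|\xi_0\|\le\delta/C$, there is exactly one solution $u:(-\infty,0]\to\mathcal U_\delta$ with $P^uu(0)=\xi_0$ and $\sup_te^{-\beta t}\|u(t)\|<\infty$. It satisfies $|u(t)|_*\le Ce^{\beta t}\|\xi_0\|$, and $u(0)$ is a Lipschitz function of $\xi_0$.*

The points $u(0)$ in (ii) form the unstable manifold, and time reversal gives the stable manifold. Every small equilibrium $e$ satisfies $\|P^ue\|\le C\|e\|^2$. Hence $u(0)$ is at distance at least $c\|\xi_0\|$ from the set of all equilibria. In particular, $0$ is orbitally unstable with respect to any symmetry group.

### 2.4 Failure in the energy space

**Theorem 2.3.** *There are $X$, $J$ and $H\in C^\infty(X)$ satisfying (H1–3) and (E), with $n^-(L)=\dim E^u=1$ and $L>0$ on $E^c$, that have the following property. For every $r>0$ there is a nonempty open set $\mathcal O\subset X$ such that the domain of $F$ is dense in $\mathcal O$, and every solution starting in $\mathcal O$ is global and satisfies $\|u(t)\|\le r$ for all $t\in\mathbf R$.*

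Thus no graph of a continuous function over $E^{cs}$ contains all the solutions that are small in the energy norm.

## 3 An invariant graph theorem

Let $U$ be a finite dimensional Euclidean space and $Z$ a Hilbert space, and write $x=(\xi,z)\in U\times Z$. Let $\mathcal B$ be the closed ball of radius $\delta$, and let $K\subset\mathcal B$ be an **arbitrary** set containing $0$. Consider
$$\dot\xi=B\xi+f(x),\qquad G(x)\dot z=g(x),\qquad x\in K.\tag{3.1}$$
Fix $M\ge1$ and $0\le\epsilon<\alpha<\beta<\lambda$, and assume:

**(A1)** $B$ is linear with $(B\xi,\xi)\ge\lambda|\xi|^2$. The map $f:K\to U$ is $M\delta$-Lipschitz and $f(0)=0$.

**(A2)** $G$ is $M$-Lipschitz from $\mathcal B$ to the bounded symmetric operators on $Z$, and $G(0)=I$.

**(A3)** $g:K\to Z$ satisfies $g(0)=0$, $\|g\|\le M\delta$, and
$$(g(x)-g(x'),z-z')\le\epsilon\|z-z'\|^2+M\delta\|x-x'\|^2.$$

The map $g$ need not be continuous. In this section $C$ and $c$ denote positive constants depending only on $B,M,\epsilon,\alpha,\beta,\lambda$, and $\delta$ is small in terms of these.

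**Theorem 3.1.** *There is a $C\delta$-Lipschitz map $h:Z\to U$ with $h(0)=0$ and the following properties. Let $x:[0,T]\to K$ be a Lipschitz solution of (3.1), and put $d(t)=\xi(t)-h(z(t))$. Then*
$$|d(T)|\ge\tfrac12e^{\beta T}|d(0)|,\qquad\text{and}\qquad d(0)=0\ \Longrightarrow\ d(T)=0.$$
*Two solutions on the graph of $h$ satisfy $\|x(T)-x'(T)\|\le Ce^{\alpha T}\|x(0)-x'(0)\|$.*

### 3.1 Differences of solutions

Let $\Pi$ denote the radial projection onto the ball of radius $\delta$ in any Hilbert space. It is $1$-Lipschitz. Extend $f$ to $\mathcal B$ by Kirszbraun's theorem, and then replace $f$ and $G$ by $f\circ\Pi$ and $G\circ\Pi$. They are now defined everywhere, with the same Lipschitz constants, and
$$|f|\le M\delta^2,\qquad \|G-I\|\le M\delta.$$

Let $\eta\ge0$. We call two locally Lipschitz curves $x,x'$ an *$\eta$-pair* if both satisfy the first equation of (3.1), $\|\dot z\|+\|\dot z'\|\le C\delta$, and almost everywhere
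$$(G(x)\dot z-G(x')\dot z',z-z')\le\epsilon\|z-z'\|^2+C\delta\|x-x'\|^2+\eta.\tag{3.2}$$
Any two solutions in $K$ form a $0$-pair. For an $\eta$-pair put
$$w=x-x'=(w_\xi,w_z),\qquad E=(G(x)w_z,w_z).$$

**Lemma 3.2.** *There is $c>0$ such that the following holds for every $\eta$-pair and all $t\ge t_0$, with $\theta=c/\delta$.*

*(a) $\|w(t)\|^2\le Ce^{C(t-t_0)}(\|w(t_0)\|^2+\eta)$.*

*(b) Suppose that at time $t_0$ we have $w_\xi\neq0$, $E\le\theta^2|w_\xi|^2$ and $\eta\le c|w_\xi|^2$. Then $|w_\xi(t)|\ge e^{\beta(t-t_0)}|w_\xi(t_0)|$, and $E/|w_\xi|^2$ never exceeds the larger of $1$ and its value at $t_0$.*

*(c) If $|w_\xi|^2\le E+C\eta$ on $[t_0,t]$, then $E(t)\le e^{2\alpha(t-t_0)}(E(t_0)+C\eta)$.*

**Proof.** We have $\|\dot x\|\le C(\delta+\|x\|)$, and the local Lipschitz constant of $\Pi$ at $x$ is at most $\min(1,\delta/\|x\|)$. So $t\mapsto G(x(t))$ is $C\delta$-Lipschitz. Also
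$$G(x)\dot w_z=G(x)\dot z-G(x')\dot z'+(G(x')-G(x))\dot z',$$
and the last term has norm at most $C\delta\|w\|$. Together with (3.2) and (A1), this gives
$$\tfrac12\dot E\le\epsilon E+C\delta(E+|w_\xi|^2)+\eta,\qquad |\dot w_\xi-Bw_\xi|\le C\delta(|w_\xi|+\sqrt E).\tag{3.3}$$
Gronwall's inequality yields (a) and (c).

For (b), take $c$ small. As long as $E\le2\theta^2|w_\xi|^2$,
$$\tfrac d{dt}|w_\xi|\ge(\lambda-C\delta-Cc)|w_\xi|\ge\beta|w_\xi|,$$
so the condition $\eta\le c|w_\xi|^2$ persists. If in addition $E\ge|w_\xi|^2$, then $\frac12\dot E\le(\epsilon+C\delta+c)E\le\alpha E$. Hence $E/|w_\xi|^2$ decreases whenever it lies in $[1,2\theta^2]$. This proves (b). ∎

### 3.2 Monotone extension

**Lemma 3.3.** *Let $\nu,\kappa,\rho>0$. Let $m$ be a map from a nonempty subset of $U\times Z$ to the ball $\{\|\tau\|\le\rho\}$ of $Z$, such that*
$$\nu\|m(x)-m(x')\|^2\le(m(x)-m(x'),z-z')+\kappa|\xi-\xi'|^2.\tag{3.4}$$
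*Then $m$ extends to a map from $U\times Z$ to the same ball which satisfies (3.4). Such a map is Lipschitz.*

**Proof.** The last statement follows from (3.4) and the Cauchy–Schwarz inequality. By Zorn's lemma it suffices to extend $m$ to one more point $(\xi,z)$. For $x_i$ in the domain, put $\tau_i=m(x_i)$ and
$$\varphi_i(\tau)=\nu\|\tau-\tau_i\|^2-(\tau-\tau_i,z-z_i)-\kappa|\xi-\xi_i|^2.$$
We need a point of the ball at which all $\varphi_i\le0$. The sets $\{\varphi_i\le0\}$ are closed and convex, and the ball is weakly compact. So it suffices to treat finitely many indices.

Let $a_i\ge0$ with $\sum a_i=1$, and let $\bar\tau=\sum a_i\tau_i$. Then
$$\sum_ia_i\varphi_i(\bar\tau)=\frac12\sum_{i,j}a_ia_j\Big(\nu\|\tau_i-\tau_j\|^2-(\tau_i-\tau_j,z_i-z_j)\Big)-\kappa\sum_ia_i|\xi-\xi_i|^2.$$
By (3.4) the first sum is at most $\frac\kappa2\sum a_ia_j|\xi_i-\xi_j|^2$, and this is at most $\kappa\sum a_i|\xi-\xi_i|^2$. So $\sum a_i\varphi_i(\bar\tau)\le0$.

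The function $\sum a_i\varphi_i(\tau)$ is convex in $\tau$ and linear in $a$. The minimax theorem therefore gives $\tau$ in the convex hull of the $\tau_i$ with $\max_i\varphi_i(\tau)\le0$. ∎

### 3.3 Proof of Theorem 3.1

*Step 1. The extended equation.* Put $\omega=\epsilon+M\delta$ and $m(x)=\omega z-g(x)$ on $K$. By (A3),
$$\|m\|\le\rho:=(\omega+M)\delta,\qquad (m(x)-m(x'),z-z')\ge-M\delta|\xi-\xi'|^2.$$
For $\nu>0$ define
$$m_\nu\big(\xi,z+\nu m(x)\big)=m(x),\qquad x\in K.$$
The preceding inequality shows that $m_\nu$ satisfies (3.4) with $\kappa=M\delta$. In particular it is well defined. Extend it by Lemma 3.3, and consider
$$\dot\xi=B\xi+f(x),\qquad G(x)\dot z=\omega\,\Pi z-m_\nu(x).\tag{3.5}$$
This is a globally Lipschitz ODE on $U\times Z$. It has the equilibrium $0$, and all its solutions satisfy $\|\dot z\|\le C\delta$. By (3.4), any two of them form a $0$-pair.

If $x'\in K$ and $x$ is arbitrary, apply (3.4) to $x$ and $(\xi',z'+\nu m(x'))$. This gives
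$$(m_\nu(x)-m(x'),z-z')\ge-M\delta|\xi-\xi'|^2-2\nu\rho^2.$$
Hence a solution of (3.1) in $K$ and a solution of (3.5) form a $2\nu\rho^2$-pair.

*Step 2. The graph for (3.5).* On $|\xi|=\delta$ we have $(\dot\xi,\xi)\ge\lambda\delta^2-M\delta^3>0$. Fix $z_0\in Z$. If every solution with $z(0)=z_0$ and $|\xi(0)|\le\delta$ left $\{|\xi|\le\delta\}$, the exit map would retract this ball of $U$ onto its boundary. So some such solution satisfies $|\xi(t)|\le\delta$ for all $t\ge0$.

For two such trapped solutions $w_\xi$ is bounded. Lemma 3.2(b) then forces $\theta|w_\xi(0)|\le\sqrt{E(0)}$. The trapped initial data therefore form the graph of a $C\delta$-Lipschitz map $h_\nu:Z\to U$ with $h_\nu(0)=0$ and $|h_\nu|\le\delta$. This graph is forward invariant under (3.5).

*Step 3. The limit.* By Tychonoff's theorem, $h_\nu$ converges pointwise along a subnet $\nu\to0$. The limit $h$ is $C\delta$-Lipschitz and $h(0)=0$.

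Let $x$ be a solution in $K$ on $[0,T]$. Let $x_\nu$ solve (3.5) with initial value $(h_\nu(z(0)),z(0))$, and put $w=x-x_\nu$. Then $w_z(0)=0$ and $w_\xi(0)\to d(0)$. Since $x_\nu(T)$ lies on the graph of $h_\nu$,
$$\big|\xi(T)-h_\nu(z(T))-w_\xi(T)\big|\le C\delta\|w_z(T)\|.\tag{3.6}$$

If $d(0)=0$, then $w(T)\to0$ by Lemma 3.2(a), and (3.6) gives $d(T)=0$.

If $d(0)\ne0$, Lemma 3.2(b) applies for small $\nu$. It gives $E(T)\le|w_\xi(T)|^2$ and $|w_\xi(T)|\ge e^{\beta T}|w_\xi(0)|$. Now (3.6) gives $|d(T)|\ge\frac12e^{\beta T}|d(0)|$ in the limit.

Finally, two solutions on the graph of $h$ satisfy $|w_\xi|^2\le E$, so Lemma 3.2(c) applies to them. ∎

## 4 An adapted inner product

The energy $\langle L\cdot,\cdot\rangle$ is indefinite. We correct it by a term whose range lies in $D(J)$, so that the correction loses no derivative.

**Lemma 4.1.** *Assume (H1–3) and let $0<\epsilon<\lambda<\lambda_u$. There is a bounded symmetric $S:X\to X^*$, with $JS$ bounded on $X$, such that $(v,v')=\langle(L+S)v,v'\rangle$ is an equivalent inner product on $X$. In it $E^u$, $E^c$ and $E^s$ are orthogonal, and*
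$$\pm(Av,v)\ge\lambda\|v\|^2\ \text{ on }E^{u,s},\qquad |(Av,v)|\le\epsilon\|v\|^2\ \text{ on }E^c\cap D(A).$$

**Proof.** By the closed graph theorem, $JS$ is bounded as soon as the range of $S$ lies in $D(J)=D(A^*)$.

The functionals vanishing on $E^c$ belong to $D(A^*)$, because $A$ commutes with $P^u+P^s$ and is bounded on its range. Since $E^c$ is $L$-orthogonal to $E^u\oplus E^s$, we may therefore replace $L$ on $E^u\oplus E^s$ by any inner product. We choose one with the required properties. It remains to treat $E^c$.

Let $P_0$ be the projection onto $\ker L$ along $X_-\oplus X_+$. By (H2) and the density of $D(J)$, there are $\ell_1,\dots,\ell_n\in D(J)$ such that $\Lambda=(P_0,\ell_1,\dots,\ell_n)$ satisfies
$$\|v\|^2\le C\big(\langle Lv,v\rangle+\|\Lambda v\|^2\big).\tag{4.1}$$
By (H3), the range of $\Lambda^*$ lies in $D(A^*)$. So $A^*\Lambda^*$ is bounded, and $\|\Lambda e^{tA}v-\Lambda v\|\le C|t|\|v\|$ for $|t|\le1$. Define $S_c$ by
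$$\langle S_cv,v\rangle=\mu\int_{\mathbf R}e^{-\epsilon|t|}\|\Lambda e^{tA}P^cv\|^2dt,\qquad\mu>0.$$
The growth on $E^c$ is polynomial, so the integral for $S_cv$ converges in the graph norm of $A^*$. Thus the range of $S_c$ lies in $D(J)$. Differentiating along the group gives $|\langle S_cv,Av\rangle|\le\frac\epsilon2\langle S_cv,v\rangle$.

For $v\in E^c$ and $0<\tau<1$,
$$\|\Lambda v\|^2\le C_\tau\mu^{-1}\langle S_cv,v\rangle+C\tau^2\|v\|^2.$$
Take $\tau$ small and then $\mu$ large. By (4.1), $L+\frac12S_c$ is uniformly positive on $E^c$. Since $\langle Lv,Av\rangle=0$, we obtain
$$|\langle(L+S_c)v,Av\rangle|\le\tfrac\epsilon2\langle S_cv,v\rangle\le\epsilon\langle(L+S_c)v,v\rangle.\qquad∎$$

## 5 Proof of Theorem 2.1

Choose $0<\epsilon<\alpha<\beta<\lambda<\lambda_u$, and give $X$ the inner product of Lemma 4.1. Let
$$P=P^c+P^s,\qquad U=E^u,\qquad B=A|_{E^u},\qquad Z=E^{cs}\cap X^k.$$
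Then
$$(Av,v)\le\epsilon\|v\|^2+C\|P^uv\|^2,\qquad v\in D(A).\tag{5.1}$$
We put the equation on $\mathcal U_\delta$ in the form (3.1), with $\delta$ replaced by a fixed multiple of itself.

### 5.1 Case (E)

Identify $X^*$ with $X$ through the new inner product. Then $L=I-S$, $D(A)=D(J)$ and $J=A+JS$. Write $H'(u)=Lu+n(u)$. The derivative $n'(u)$ is symmetric and Lipschitz, and $n(0)=0$, $n'(0)=0$.

Let $p=u+n(u)$. Then $H'(u)=p-Su$, so $H'(u)\in D(J)$ if and only if $p\in D(A)$. In that case
$$F(u)=Ap+JSn(u).\tag{5.2}$$
We use the coordinates
$$\xi=P^uu,\qquad z=Pp.$$
The map $u\mapsto x=u+Pn(u)$ is a local diffeomorphism with Lipschitz derivative, equal to $I$ at $0$. By (5.2),
$$\dot\xi=B\xi+f,\qquad f=BP^un+P^uJSn.$$
Next, $\dot z=(I+Pn'P)P\dot u+Pn'\dot\xi$. Let $G=(I+Pn'P)^{-1}$ on $Z$. Then
$$G(x)\dot z=Az+r(x),\qquad r=PJSn+GPn'(B\xi+f).\tag{5.3}$$
The functions $f$ and $r$ vanish at $0$ and are $C\delta$-Lipschitz on the ball of radius $\delta$. Moreover $|u|_*$ is comparable to $\|x\|+\|Az\|$. By (5.1), hypotheses (A1–3) hold when $K$ is the image of $\mathcal U_\delta$.

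### 5.2 Case (Q)

Use the norm $\|v\|_k^2=\|v\|^2+\|A^kv\|^2$ and the linear coordinates $\xi=P^uu$, $z=Pu$. The splitting $X^k=U\oplus Z$ is orthogonal, and $(B\xi,\xi)_k\ge\lambda\|\xi\|_k^2$.

For a symmetric operator $\tilde L$, with $\tilde A=J\tilde L$, put
$$\mathcal E_{\tilde L}(v,v')=\langle(\tilde L+S)v,v'\rangle+\langle(\tilde L+S)\tilde A^kv,\tilde A^kv'\rangle.$$
By (Q), $\mathcal E_{L(u)}$ is a bounded symmetric form on $X^k$ that depends in a Lipschitz way on $u\in X^k$. At $u=0$ it is the inner product of $X^k$. Let $G(u)$ be the operator representing it on $Z$, and put
$$f(u)=P^u(F(u)-Au),\qquad g(u)=G(u)PF(u).$$
Then (A2) holds, and $\|g\|_k\le C\delta$ on $K=\mathcal U_\delta$.

Let $u,u'\in K$ and $w=u-u'$. Put
$$\bar L=\int_0^1L(u'+sw)\,ds,\qquad\bar A=J\bar L.$$
Then $F(u)-F(u')=\bar Aw$. Also $\|\bar L-L\|\le C\delta$, and $\bar A-A$ has norm at most $C\delta$ from $X^{j+1}$ to $X^j$ for $0\le j\le k$. The identity $f(u)-f(u')=P^u(\bar A-A)w$ gives (A1).

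Since $U$ is a finite dimensional subspace of $X^{k+1}$,
$$P\bar Aw-\bar Aw_z=-P^u(\bar A-A)w_z+P(\bar A-A)w_\xi=O(\delta\|w\|_k)\quad\text{in }X^k.\tag{5.4}$$
For $v\in X^1$ we have $\langle\bar Lv,J\bar Lv\rangle=0$, and hence
$$\langle(\bar L+S)v,\bar Av\rangle=-\langle\bar Lv,JSv\rangle=(Av,v)+O(\delta\|v\|^2).$$
Apply this and (5.1) to $v=w_z$ and to $v=\bar A^kw_z$. The latter vector differs from $A^kw_z\in E^{cs}$ by $O(\delta\|w\|_k)$ in $X$. We obtain
$$\mathcal E_{\bar L}(\bar Aw_z,w_z)\le\epsilon\|w_z\|_k^2+C\delta\|w\|_k^2.\tag{5.5}$$

The forms $\mathcal E_{L(u)}$ and $\mathcal E_{L(u')}$ differ from $\mathcal E_{\bar L}$ by $O(\|w\|_k)$, and $\|F\|_k\le C\delta$ on $K$. Therefore
$$(g(u)-g(u'),w_z)_k=\mathcal E_{\bar L}(P\bar Aw,w_z)+O(\delta\|w\|_k^2).$$
Now (5.4) and (5.5) give (A3).

### 5.3 Completion of the proof

Let $h$ be given by Theorem 3.1, and put $\phi^u(u)=h(z(u))$. In case (E), first compose with the radial projection onto a small ball, so that $\phi^u$ is defined on all of $X$. Replacing $J$ by $-J$ reverses time, exchanges $E^u$ and $E^s$, and yields $\phi^s$. Theorem 3.1 gives (i), (ii) and the first estimate of (iii).

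For the second estimate of (iii), taking $u'=0$ bounds $\|u(T)\|_k$. Repeat the derivation of (3.3) for the curve $x(t)$ and the constant $x(0)$. The only new term is $C\|F(u(0))\|_k\|w\|$. Hence
$$\|u(s)-u(0)\|_k\le Cs\|F(u(0))\|_k\qquad\text{for small }s>0.$$
Apply the first estimate of (iii) to $u(\cdot+s)$ and $u$, and let $s\to0$. This gives
$$\|F(u(t))\|_k\le Ce^{\alpha t}\|F(u(0))\|_k$$
for almost every $t$.

The function $F(u(t))$ is weakly continuous in $X^k$. Indeed it is bounded, it is continuous against $D(J)$ in case (E), and it is continuous in $X^{k-1}$ in case (Q). So the bound holds for every $t$. In both cases $|u|_*$ is comparable to $\|u\|_k+\|F(u)\|_k$ on $\mathcal U_\delta$, which finishes the proof. ∎

## 6 Proof of Theorem 2.2

We work in the coordinates of Section 5.1. Uniqueness in (i) follows from Lemma 3.2(a). For existence we use the Yosida approximation, as in [4].

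The operator $D=A|_Z-\epsilon$ generates a contraction semigroup. Put
$$R_\nu=(I-\nu D)^{-1},\qquad A_\nu=\epsilon+DR_\nu.$$
Replace $A$ by $A_\nu$ in (5.3). The resulting *$\nu$-system* is an ODE. It satisfies (A1–3), uniformly in $\nu$, on
$$K_\nu=\{\|x\|\le\delta,\ \|A_\nu z\|\le\delta\}.$$
Along its solutions $\|x\|+\|\dot x\|$ is comparable to $\|x\|+\|A_\nu z\|$.

Since $z=R_\nu z-\nu DR_\nu z$ and $D$ is dissipative, a solution of the $\nu$-system in $K_\nu$ and a solution of the $\nu'$-system in $K_{\nu'}$ form a $C(\nu+\nu')$-pair.

Suppose such solutions converge locally uniformly to $x$ as $\nu\to0$. Then $R_\nu z_\nu\to z$ and $DR_\nu z_\nu$ is bounded. So $z(t)\in D(A)$ and $A_\nu z_\nu(t)\rightharpoonup Az(t)$. Hence $x$ solves the original equation and inherits the bounds on $x_\nu$.

*Proof of (i).* Apply Lemma 3.2(a) to a solution of the $\nu$-system paired with $0$, and paired with its time translates. As long as it stays in $K_\nu$ and $0\le t\le1$,
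$$\|x(t)\|+\|\dot x(t)\|\le C(\|x(0)\|+\|\dot x(0)\|)\le C|u_0|_*.$$
So it stays in $K_\nu$ on $[0,1]$ if $|u_0|_*\le\delta/C$. By Lemma 3.2(a) again, these solutions converge as $\nu\to0$. Time reversal gives the interval $[-1,0]$.

*Proof of (ii).* Let $\rho=\delta/C_1$ with $C_1$ large. Solve the $\nu$-system with $x(0)=(a,0)$, where $0<|a|\le\rho$.

Lemma 3.2(b), applied to $x$ and $0$, shows that $\|z\|\le2|\xi|$ and that $|\xi|$ grows at rate at least $\beta$. At $t=0$ we have $\|\dot z\|\le C\delta|a|$ and $|\dot\xi|\ge\lambda|a|/2$. So the same lemma applies to $x(\cdot+s)$ and $x$ for small $s$, and it gives $\|\dot z\|\le2|\dot\xi|$. Hence
$$\|x\|+\|A_\nu z\|\le C|\xi|,$$
and the solution remains in $K_\nu$ as long as $|\xi|\le\rho$.

Stop the solution at time $1/\nu$, or earlier if $|\xi|$ reaches $\rho$. The map sending $a$ to the final value of $\xi$ is a continuous self-map of $\{|a|\le\rho\}$. It is the identity on the boundary, so it is onto. After a shift of time, for each $|\xi_0|<\rho$ we obtain a solution $x_\nu$ on $[-1/\nu,0]$ with
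$$\xi_\nu(0)=\xi_0,\qquad\|x_\nu(t)\|+\|A_\nu z_\nu(t)\|\le Ce^{\beta t}|\xi_0|.$$

Let $w=x_\nu-x_{\nu'}$ and $\eta=C(\nu+\nu')$. Since $w_\xi(0)=0$, Lemma 3.2(b) forces $|w_\xi|^2\le E+C\eta$ at all times. By Lemma 3.2(c), for $-N\le t\le0$,
$$\|w(t)\|^2\le Ce^{2\alpha N}\big(e^{-2\beta N}+\eta\big).$$
Let $\nu,\nu'\to0$ and then $N\to\infty$. Since $\alpha<\beta$, the $x_\nu$ converge locally uniformly. The limit is the required solution, after adjusting $\delta$ by a constant factor.

Finally, consider two solutions in $\mathcal U_\delta$ that are $O(e^{\beta t})$ as $t\to-\infty$. Suppose $E>|w_\xi|^2$ at $t=0$. By Lemma 3.2(a) and (b), the same then holds at all earlier times. Lemma 3.2(c) gives $E(0)\le Ce^{2(\alpha-\beta)N}$ for every $N$, which is a contradiction. So $E(0)\le|w_\xi(0)|^2$. This is the Lipschitz dependence on $\xi_0$. Uniqueness follows from it and from Lemma 3.2(a) with time reversed. ∎

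## 7 Proof of Theorem 2.3

We couple a saddle to oscillators of very high frequency. A small amount of energy in one of them creates a small potential well at the saddle, much as in Kapitza's pendulum. A correction term, of the kind used in Berry's transitionless driving [3], makes the adiabatic invariants exact.

Regard $X=\mathbf R^2\times\ell^2(\mathbf N;\mathbf C^2)$ as a real Hilbert space, identified with its dual, and write $u=(q,p,z)$. Put
$$\omega_n=e^n,\qquad b_n=\frac1{2n},\qquad J(q,p,z)=\big(p,-q,(-i\omega_nz_n)_n\big).$$
Define
$$\Sigma=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad\sigma=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad M_n(q)=\begin{pmatrix}b_n&q\\q&-b_n\end{pmatrix}=\rho_ne^{\theta_n\Sigma}\sigma e^{-\theta_n\Sigma},$$
where $\rho_n=\sqrt{q^2+b_n^2}$ and $\theta_n=\frac12\arctan(q/b_n)$. Let
$$s_n=\tfrac12(i\Sigma z_n,z_n),\qquad y=p+\sum_n\omega_n^{-1}\theta_n'(q)s_n,$$
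$$H=\tfrac12(y^2-q^2)+\tfrac12\sum_n\big(|z_n|^2+(M_n(q)z_n,z_n)\big).$$

Each derivative of $\theta_n$ is bounded by a constant times a power of $n$, so $H\in C^\infty(X)$. The Hessian at $0$ is
$$p^2-q^2+\sum_n\big(|z_n|^2+b_n(\sigma z_n,z_n)\big).$$
Thus (H1–3) and (E) hold, $n^-(L)=\dim E^u=1$, and $L>0$ on $E^c$. Near $0$, the domain of $F$ is the dense set where $\sum\omega_n^2|z_n|^2<\infty$.

The equations of motion give
$$\dot q=y,\qquad\dot z_n=-i\omega_n(1+M_n)z_n+y\theta_n'\Sigma z_n.$$
So $a_n=e^{-\theta_n\Sigma}z_n$ satisfies the diagonal equation $\dot a_n=-i\omega_n(1+\rho_n\sigma)a_n$. Therefore $|z_n|$ and $I_n=\frac12(\sigma a_n,a_n)$ are conserved. Moreover
$$\dot s_n=-\omega_n(\Sigma z_n,M_nz_n),\qquad\tfrac12(M_n'z_n,z_n)=\rho_n'I_n-\theta_n'(\Sigma z_n,M_nz_n).$$
Using $\dot p=-\partial_qH$, we find
$$\dot y=q-\tfrac12\sum_n(M_n'z_n,z_n)+\sum_n\omega_n^{-1}\theta_n'\dot s_n=-V'(q),\qquad V(q)=-\tfrac12q^2+\sum_nI_n\rho_n(q).$$
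For data in the domain of $F$, the potential $V$ is $C^2$. These formulas then determine a unique solution, which conserves $\frac12y^2+V(q)$.

Let $\mu>0$ be small, and choose $N$ with $b_N\le\mu/4$. Let $u_*$ have $q=p=0$, $z_N=(\sqrt{2\mu},0)$, and all other $z_n=0$. At $u_*$ we have $y=0$, $I_N=\mu$, and
$$V(\pm\mu)-V(0)\ge-\tfrac12\mu^2+\mu(\mu-b_N)\ge\tfrac14\mu^2.$$
The map $u\mapsto(q,y,(I_n))$ is continuous from $X$ to $\mathbf R^2\times\ell^1$. So in a neighborhood $\mathcal O$ of $u_*$ we have $|q|<\mu$, $\|z\|^2\le3\mu$, and $\frac12y^2+V(q)<V(\pm\mu)$.

A solution starting in $\mathcal O$ therefore satisfies $|q|<\mu$ and $|y|\le C\mu$ for all time, while $\|z\|$ is constant. Hence it is global and $\|u(t)\|\le C\sqrt\mu$. ∎

## 8 Hamiltonian PDE models

In each model the unknown $u$ is the deviation from a given steady state. The theorems apply whenever that state is spectrally unstable.

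### 8.1 KdV type equations

Consider a solitary or periodic traveling wave $u_c$ of
$$\partial_tv+\partial_xf(v)-\partial_x\mathcal Mv=0,$$
where the symbol of $\mathcal M$ is comparable to $|\xi|^m$ for large $|\xi|$. Hypotheses (H1–3), with $J=\partial_x$ and $X=H^{m/2}$, are verified in [14, Sections 11.1–11.2].

Condition (E) holds whenever the potential energy has a Lipschitz Hessian on $H^{m/2}$. This is so, for example, if $f(v)=v^2$ and $m\ge1/3$. If $f$ and $u_c$ are smooth, then $X^j=H^{m/2+j(m+1)}$ and (Q) holds with $k=1$ for every $m>0$.

For instance, take $\mathcal M=|D|^m$, $f(v)=v^2$ and $1/3<m<1/2$. At the ground state, $n^-(L)=1$ and $\ker L$ is spanned by $\partial_xu_c$ [7]. Its momentum is proportional to $c^{2-1/m}$, so the wave is spectrally unstable by [14, Corollary 11.1]. It therefore has all five invariant manifolds and is orbitally unstable. No well-posedness theory in $H^{m/2}$ is needed.

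### 8.2 Quasilinear wave equations

On $\mathbf T^d$ let
$$H(\varphi,\pi)=\int\tfrac12\pi^2+W(x,\varphi,\nabla\varphi)\,dx,$$
with $W$ smooth and the canonical $J$. Consider a smooth static solution along which the Hessian of $W$ in the variable $\nabla\varphi$ is positive definite.

On $X=H^1\times L^2$, the form $L$ is a compact perturbation of a uniformly positive one, so (H1–3) hold. Elliptic regularity gives $X^j=H^{j+1}\times H^j$. If $k>d/2+1$ and $u\in X^k$, the coefficients of $H''(u)$ lie in $H^k$, which is a multiplier algebra of $H^j$ for $0\le j\le k$. So (Q) holds.

### 8.3 Capillary-gravity water waves

Let $d=1$ or $2$, and consider irrotational waves over $\mathbf T^d$ with depth $h_0$, gravity $g>0$ and surface tension $\tau>0$. In a frame moving with velocity $c$, the equations take the form (1.1) with the canonical $J$ and
$$H(\eta,\psi)=\int\tfrac12\psi\,\mathcal G(\eta)\psi+\tfrac g2\eta^2+\tau\sqrt{1+|\nabla\eta|^2}+\psi\,c\cdot\nabla\eta\ dx.$$
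Here $\mathcal G(\eta)$ is the Dirichlet–Neumann operator. We use three standard facts about it [12, Chapter 3 and Appendix A].

- For $s>d/2+1$ and $\frac12\le s'\le s$, the operator $\mathcal G(\eta):H^{s'}\to H^{s'-1}$ is analytic in $\eta\in H^s$, as long as $\min\eta>-h_0$.
- Its derivative is $(\mathcal G'(\eta)\zeta)\psi=-\mathcal G(\eta)(\mathsf B\zeta)-\nabla\cdot(\mathsf V\zeta)$, where
$$\mathsf B=\frac{\mathcal G(\eta)\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\qquad\mathsf V=\nabla\psi-\mathsf B\nabla\eta.$$
- For smooth $\eta$ it is a nonnegative, symmetric, elliptic operator of order one.

**Theorem 8.1.** *At every smooth, periodic, spectrally unstable traveling wave, the conclusions of Theorem 2.1 hold with $X^k=H^{11/2}\times H^5$ and with $\mathcal U_\delta$ a ball in $H^7\times H^{13/2}$.*

**Proof.** Take $X=H^1\times H^{1/2}$. The Hessian of $H$ at $(\eta,\psi)$, evaluated on $(\zeta,\chi)$, is
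$$\int(\chi-\mathsf B\zeta)\,\mathcal G(\eta)(\chi-\mathsf B\zeta)+2\zeta(\mathsf V-c)\cdot\nabla\chi+(g+\mathsf B\nabla\cdot\mathsf V)\zeta^2+\tau\,a(\nabla\eta)\nabla\zeta\cdot\nabla\zeta\ dx,\tag{8.1}$$
where $a(p)$ is the Hessian of $\sqrt{1+|p|^2}$.

At the traveling wave this form is bounded on $X$, and it is at least
$$c_0\|(\zeta,\chi)\|_X^2-C\|(\zeta,\chi)\|^2_{H^{1/2}\times L^2}$$
for some $c_0>0$. The embedding of $X$ in $H^{1/2}\times L^2$ is compact, so (H1–3) hold.

The leading terms of $A(\zeta,\chi)$ are $\mathcal G\chi$ and $\tau\nabla\cdot(a\nabla\zeta)$. In the scale $H^{s+1/2}\times H^s$, the other terms are of lower order by at least half a derivative. Elliptic regularity then gives
$$X^j=H^{1+3j/2}\times H^{1/2+3j/2}.$$

Take $k=3$. The vector field $F$ is analytic from $X^{j+1}$ to $X^j$ for $j=2,3$. This gives the cases $j=2,3$ of (Q).

The functions $\mathsf B,\mathsf V\in H^4$ are analytic in $u\in X^3$. By (8.1), both $L(u):X\to X^*$ and $A(u):X^1\to X$ are then Lipschitz in $u\in X^3$. This gives the case $j=0$, and the case $j=1$ follows by interpolation. ∎

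The Cauchy problem is locally well posed in $H^7\times H^{13/2}$ [1]. Examples of unstable waves are the Benjamin–Feir unstable waves of [8], considered on a large multiple of their period. The stable and unstable manifolds for this problem were constructed in [20].

## References

[1] T. Alazard, N. Burq, C. Zuily, On the water-wave equations with surface tension, *Duke Math. J.* 158 (2011).

[2] P. W. Bates, C. K. R. T. Jones, Invariant manifolds for semilinear partial differential equations, *Dynamics Reported* 2 (1989).

[3] M. V. Berry, Transitionless quantum driving, *J. Phys. A* 42 (2009).

[4] H. Brezis, *Opérateurs maximaux monotones et semi-groupes de contractions dans les espaces de Hilbert*, North-Holland, 1973.

[5] S.-N. Chow, K. Lu, Invariant manifolds for flows in Banach spaces, *J. Differential Equations* 74 (1988).

[6] H. Debrunner, P. Flor, Ein Erweiterungssatz für monotone Mengen, *Arch. Math.* 15 (1964).

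[7] R. L. Frank, E. Lenzmann, Uniqueness of non-linear ground states for fractional Laplacians in $\mathbf R$, *Acta Math.* 210 (2013).

[8] T.-Y. Hsiao, A. Maspero, Full Benjamin–Feir instability of capillary-gravity Stokes waves in finite depth, preprint, 2025.

[9] J. Jin, Z. Lin, C. Zeng, Dynamics near the solitary waves of the supercritical gKDV equations, *J. Differential Equations* 267 (2019).

[10] T. Kato, The Cauchy problem for quasi-linear symmetric hyperbolic systems, *Arch. Rational Mech. Anal.* 58 (1975).

[11] M. D. Kirszbraun, Über die zusammenziehende und Lipschitzsche Transformationen, *Fund. Math.* 22 (1934).

[12] D. Lannes, *The Water Waves Problem*, Amer. Math. Soc., 2013.

[13] Z. Lin, C. Zeng, Unstable manifolds of Euler equations, *Comm. Pure Appl. Math.* 66 (2013).

[14] Z. Lin, C. Zeng, Instability, index theorem, and exponential trichotomy for linear Hamiltonian PDEs, *Mem. Amer. Math. Soc.* 275 (2022). Numbering follows the arXiv version.

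[15] Z. Lin, Y. Wang, C. Zeng, Unstable manifolds of stratified Euler equations, arXiv:2608.05370.

[16] A. Mielke, Reduction of quasilinear elliptic equations in cylindrical domains with applications, *Math. Methods Appl. Sci.* 10 (1988).

[17] G. J. Minty, On the extension of Lipschitz, Lipschitz–Hölder continuous, and monotone functions, *Bull. Amer. Math. Soc.* 76 (1970).

[18] K. Nakanishi, W. Schlag, *Invariant Manifolds and Dispersive Hamiltonian Evolution Equations*, Eur. Math. Soc., 2011.

[19] M. Renardy, A centre manifold theorem for hyperbolic PDEs, *Proc. Roy. Soc. Edinburgh Sect. A* 122 (1992).

[20] J. Shatah, C. Zeng, Invariant manifolds for capillary waves and a class of quasilinear PDEs, arXiv:2602.17844.
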